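# Chordal Vertex Deletion in Single-Exponential Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that decides in time $14.37^k n^{O(1)}$ whether an $n$-vertex graph can be made chordal by deleting at most $k$ vertices. The best previous bound was $2^{O(k\log k)}n^{O(1)}$, due to Cao and Marx, and the existence of a single-exponential algorithm was open. As a consequence, a largest induced chordal subgraph can be found in time $O(1.931^n)$.

## 1. Introduction

A *hole* is an induced cycle of length at least four. A graph is *chordal* if it has no hole. Given a graph $G$ and an integer $k$, Chordal Vertex Deletion (ChVD) asks for a set $X$ of at most $k$ vertices such that $G-X$ is chordal.

### Previous results

Marx [12] proved that ChVD is fixed-parameter tractable. Cao and Marx [3] gave an algorithm with running time $2^{O(k\log k)}n^{O(1)}$, which has been the best known dependence on $k$ since 2014. Polynomial kernels were found by Jansen and Pilipczuk [9] and by Agrawal et al. [1]. Włodarczyk [15] gave an algorithm that is single-exponential in the treewidth, and asked about improving the dependence on $k$.

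In November 2026, Guillemot [8] recorded that the existence of a $c^k n^{O(1)}$ algorithm remains open. He solved the disjoint compression version in time $O((L+1)^{3k}k^2n^4)$, where $L$ is the length of a longest induced path outside the given deletion set. This is single-exponential when $L$ is bounded.

In terms of $n$ alone, the best bound we know of is $O(2^{\lambda n})$ for some constant $\lambda<1$, due to Bliznets, Fomin, Pilipczuk and Villanger [2].

### New results

We settle the question for all graphs.

**Theorem 1.** *ChVD can be solved deterministically in time $(158/11)^k\,n^{O(1)}\le 14.37^k\,n^{O(1)}$ and polynomial space. The algorithm returns a deletion set when one exists.*

**Corollary 2.** *A largest induced chordal subgraph can be found deterministically in time $O(1.931^n)$.*

Theorem 1 follows by iterative compression [13] from the next statement.

**Theorem 3.** *Let $S\subseteq V(G)$ be given with $G-S$ chordal. In time $7^k(21/11)^{|S|}n^{O(1)}$ and polynomial space, one can find a set $X\subseteq V(G)\setminus S$ with $|X|\le k$ and $G-X$ chordal, or decide that there is none.*

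### The approach and its sources

We start from the strategy that Eiben, Ganian and Kwon [5] used for deletion to distance-hereditary graphs. After iterative compression, the old solution $S$ is undeletable. Each branch either spends budget or joins two parts of $S$, as in the Feedback Vertex Set algorithm of Chen et al. [4]. Long holes are never branched on vertex by vertex. They are rerouted through *bypassing vertices* that are known to survive.

Two things fail for chordal graphs. First, a vertex adjacent to both ends of a long induced path always creates an obstruction to being distance-hereditary, but it need not create a hole: it may be adjacent to the whole path. Second, a connection between two parts of $S$ can be long and wide, so we can afford neither to enumerate its cuts nor to guess a surviving path. We use three steps to overcome this.

1. **Nesting.** We modify the graph so that adjacent vertices of $S$ have nested closed neighbourhoods. The larger vertex is then available as a bypass for the smaller. The operation used is the Kelmans transformation [10] from extremal graph theory.
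2. **Canonical cuts.** We find connections for which a bypass argument leaves essentially one cut of each size to consider. Replacing a cut by a canonical one is in the spirit of [3, 11]. We find these connections by scanning a perfect elimination ordering; Guillemot [8] uses a related rule to select paths.
3. **Merging.** If a connection between two vertices of $S$ survives, we replace both by one new undeletable vertex that bypasses the whole connection. Its neighbourhood does not depend on which path survives. This decreases $|S|$.

## 2. Preliminaries

Graphs are finite and simple. For a vertex set $A$, let $N(A)$ be the set of vertices outside $A$ with a neighbour in $A$, and let $N[A]=A\cup N(A)$. Neighbourhoods and degrees refer to $G$ unless stated otherwise. The empty set is a clique. The *interior* of a path or walk is what remains after removing its two ends.

We use two standard characterizations. Both can be computed in polynomial time.

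* A graph is chordal if and only if it is the intersection graph of subtrees $T_u$ of a tree [7]. Subtrees have the Helly property: pairwise intersecting subtrees share a node.
* A graph is chordal if and only if it has a *perfect elimination ordering*, in which the later neighbours of each vertex form a clique (see [14]).

**Lemma 4.**

**(a)** *Suppose that $x$ has two distinct nonadjacent neighbours joined by a walk whose interior avoids $N[x]$. Then $x$ and some vertices of the walk induce a hole.*

**(b)** *In a chordal graph, a vertex outside an induced path $P$ that is adjacent to both ends of $P$ is adjacent to all of $P$.*

**(c) (Bypass.)** *Let $R$ be an induced path and $W$ a path with the same ends. Suppose that some interior vertex $z$ of $R$ is neither equal nor adjacent to any interior vertex of $W$. Then $G[V(R)\cup V(W)]$ has a hole.*

*Proof.* For (a), take a shortest path between the two neighbours within the vertex set of the walk, and add $x$. For (b), a maximal run of non-neighbours on $P$ would give a hole by (a). For (c), apply (a) to $z$. Its two neighbours on $R$ are nonadjacent, and they are joined by the walk formed by $W$ and the two parts of $R-z$. ∎

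An *instance* is a triple $(G,S,k)$ with $k\ge0$ such that $H=G-S$ is chordal. A *solution* is a set $X\subseteq V(H)$ with $|X|\le k$ and $G-X$ chordal. Every hole of $G$ meets $S$.

A *branching family* $\mathcal F$ is a family of nonempty subsets of $V(H)$. It is *successful* if some solution contains one of its members. Its *weight* is
$$\sum_{Z\in\mathcal F}7^{-|Z|}.$$
To *branch on* $\mathcal F$ means to solve $(G-Z,S,k-|Z|)$ for every $Z\in\mathcal F$ with $|Z|\le k$, and to add $Z$ to any solution found. This yields a solution exactly when $\mathcal F$ is successful.

## 3. Nesting the undeletable vertices

Let $st$ be an edge. To *uncross* $st$, replace $s$ and $t$ by two adjacent vertices $s\vee t$ and $s\wedge t$. Any other vertex is made adjacent to $s\vee t$ if it was adjacent to at least one of $s,t$, and to $s\wedge t$ if it was adjacent to both. If $s,t\in S$, the new vertices replace them in $S$. Thus $H$ and $|S|$ are unchanged.

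**Lemma 5.** *If $G$ has no hole of length four, then uncrossing an edge of $G[S]$ does not change the set of solutions.*

*Proof.* Uncrossing commutes with deleting vertices of $H$, and deletion creates no holes. It therefore suffices to show that $G$ is chordal if and only if the uncrossed graph $G'$ is.

Suppose that $G$ is chordal, and take a subtree representation. Represent $s\vee t$ by $T_s\cup T_t$ and $s\wedge t$ by $T_s\cap T_t$. Both are nonempty subtrees. By the Helly property, this represents $G'$.

Conversely, suppose that $G'$ is chordal and $G$ has a hole $C$. Then $C$ has length at least five and contains $s$ or $t$. If it contains both, replacing them by $s\vee t$ gives a hole of $G'$, a contradiction.

By symmetry, assume that $s\in V(C)$ and $t\notin V(C)$. Write $C-s=p_1\dots p_m$. The vertex $s\vee t$ is adjacent to $p_1$ and $p_m$, hence to every $p_i$ by Lemma 4(b). So $t$ is adjacent in $G$ to $p_2,\dots,p_{m-1}$. It is also adjacent to $p_1$, since otherwise $s\,p_1p_2\,t$ is a hole of length four. Likewise it is adjacent to $p_m$. The neighbours of $s\wedge t$ on $C-s$ are therefore exactly $p_1$ and $p_m$. This gives a hole of $G'$, a contradiction. ∎

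Call an instance *nested* if $N[s]\subseteq N[t]$ or $N[t]\subseteq N[s]$ for every edge $st$ of $G[S]$. Consecutive vertices of a hole have incomparable closed neighbourhoods. Hence:

> **(N)** In a nested instance, no hole contains two adjacent vertices of $S$.

Uncrossing an edge $st$ with incomparable closed neighbourhoods preserves the degrees of all other vertices. It increases $\sum_u|N[u]|^2$ by
$$2\,|N[s]\setminus N[t]|\cdot|N[t]\setminus N[s]|>0.$$
So at most $n^3$ such operations can be performed in a row.

## 4. Pockets and canonical cuts

For $D\subseteq V(H)$, write $N_H(D)=N(D)\setminus S$ and $N_S(D)=N(D)\cap S$. A nonempty connected set $D\subseteq V(H)$ is a *pocket* if $N_H(D)$ and $N_S(D)$ are cliques and $G[N[D]]$ is chordal.

**Lemma 6.** *Let $D$ be a pocket and $C$ a hole. Then $C$ has a vertex outside $N[D]$. Every maximal subpath of $C$ inside $D$ is the interior of a subpath of $C$ with nonadjacent ends, one in $N_H(D)$ and the other in $N_S(D)$.*

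*Proof.* Since $G[N[D]]$ is chordal, $C$ has a vertex $z\notin N[D]$. The path $C-z$ is induced and its ends are outside $D$. So a maximal subpath inside $D$ is flanked by two distinct nonadjacent vertices of $N(D)$. They cannot lie in the same clique. ∎

A *channel* is a triple $(D,q,s)$ in which $D$ is a pocket, $q\in N_H(D)$ and $s\in N_S(D)$ are nonadjacent, and
$$N[t]\subseteq N[s]\quad\text{for every }t\in N_S(D)\setminus N(q).\tag{1}$$
A set $X$ *cuts* the channel if $G$ has no $q$–$s$ path with interior in $D\setminus X$. This does not depend on whether $q\in X$.

**Lemma 7.** *Given a channel $(D,q,s)$, one can compute in polynomial time a branching family $\mathcal Z$ of weight at most $1/6$ and a vertex $y^*\in D$ with the following property. Suppose that a solution $X$ cuts the channel and that at least one of the following holds:*

**(a)** $y^*\notin X$;

**(b)** *$q\notin X$ and $G[N[q]]$ is chordal.*

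*Then $\mathcal Z$ is successful.*

*Proof.* The graph $F=G[D\cup\{q,s\}]$ is connected and chordal. Take a subtree representation of $F$. Let $\tau_0\tau_1\dots\tau_m$ be the shortest path in the tree from $T_q$ to $T_s$. We have $m\ge1$. For $1\le i\le m$, put
$$Y_i=\{u\in V(F):\tau_{i-1},\tau_i\in T_u\}.$$
Each $Y_i$ is a clique contained in $D$, and it is nonempty because $F$ is connected. We need three properties.

* **(i)** *A set $X$ that cuts the channel contains some $Y_i$.* Otherwise choose $u_i\in Y_i\setminus X$ for each $i$. Consecutive terms of $q,u_1,\dots,u_m,s$ are equal or adjacent, so the channel is not cut.
* **(ii)** *If $i\le j$, every path in $F$ from a vertex of $Y_i$ to $s$ meets $Y_j$.* The union of the subtrees of its vertices is connected and contains $\tau_{i-1}$ and $\tau_m$. So one of these subtrees contains the edge $\tau_{j-1}\tau_j$.
* **(iii)** *We have $Y_1=Y_1\cap N(q)\supseteq Y_2\cap N(q)\supseteq\cdots$.* Indeed, $\tau_0\in T_q$, and a subtree that meets $T_q$ and contains $\tau_j$ contains $\tau_0,\dots,\tau_j$.

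For each size that occurs among $Y_1,\dots,Y_m$, put the last set of that size into $\mathcal Z$. The weight of $\mathcal Z$ is at most $\sum_{r\ge1}7^{-r}=1/6$. Choose $y^*$ in the last nonempty set $Y_i\cap N(q)$. By (iii), every $Y_i$ that meets $N(q)$ contains $y^*$.

Let $X$ be as in the statement. By (i), there is an $i$ with $Y_i\subseteq X$. Let $j\ge i$ be the last index with $|Y_j|=|Y_i|$, so that $Y_j\in\mathcal Z$. Put
$$X'=(X\setminus Y_i)\cup Y_j.$$
Since $|X'|\le|X|$, it suffices to prove that $G-X'$ is chordal.

Suppose that $C$ is a hole of $G-X'$. It meets $X$, so it contains a vertex $y\in Y_i$. By Lemma 6, $y$ is an interior vertex of a subpath $P$ of $C$ with interior in $D$ and with nonadjacent ends $a\in N_H(D)$ and $b\in N_S(D)$. Let $R$ be the other $a$–$b$ subpath of $C$. Since $Y_i$ is a clique inside $D$ that contains $y$, the path $R$ avoids $Y_i$. It also avoids $X'$, so it avoids $X$.

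Suppose that $b$ is not adjacent to $q$. Then $N[b]\subseteq N[s]$ by (1). Follow $P$ from $y$ to the neighbour of $b$, and then step to $s$. This path lies in $F$ and avoids $Y_j$, contradicting (ii).

So $b$ is adjacent to $q$. Then $a\ne q$, and $a$ is adjacent to $q$ because $N_H(D)$ is a clique. By Lemma 4(b), applied in $G[N[D]]$, the vertex $q$ is adjacent to all of $P$. In particular $y\in Y_i\cap N(q)$, so $y^*\in Y_i\subseteq X$. Thus (a) fails, and (b) must hold.

Since $G[N[q]]$ is chordal, $C$ has a vertex outside $N[q]$. This vertex is in the interior of $R$. Lemma 4(c), with the bypass $W=a\,q\,b$, gives a hole within $V(R)\cup\{q\}$. That hole avoids $X$, a contradiction. ∎

## 5. The branching step

Throughout this section, the instance is nested and $G$ is not chordal.

### 5.1 Where to branch

Let $v_1,\dots,v_h$ be a perfect elimination ordering of $H$. Let $B_i$ be the vertex set of the component of $H[\{v_1,\dots,v_i\}]$ that contains $v_i$. Every component of the subgraph induced by a prefix of the ordering equals $B_j$, where $v_j$ is its last vertex.

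Some $B_i$ is not a pocket. Otherwise every component $D$ of $H$ would be a pocket with $N_H(D)=\emptyset$. By Lemma 6 no hole would meet $H$, and by (N) no hole lies inside $S$.

Take the least $i$ such that $B_i$ is not a pocket, and put
$$v=v_i,\qquad B=B_i,\qquad Q=N_H(B)\cup\{v\},\qquad U=S\cup B\cup Q.$$
Call the components of $H[B\setminus\{v\}]$ the *children*. The set $U$ is the disjoint union of $S$, $Q$ and the children, and $N[B]\subseteq U$. There are no edges between distinct children.

**Lemma 8.** *The set $Q$ is a clique. Every child $D$ is a pocket with $v\in N_H(D)\subseteq Q$.*

*Proof.* Each $u\in N_H(B)$ comes after $v$ in the ordering. Take a shortest $v$–$u$ path in $H[B\cup\{u\}]$. If it had interior vertices, the earliest of them would have two nonadjacent later neighbours, which is impossible. So $N_H(B)$ consists of later neighbours of $v$, and $Q$ is a clique.

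A child $D$ is a component of $H[\{v_1,\dots,v_{i-1}\}]$. It therefore equals $B_j$ for some $j<i$ and is a pocket. Finally, $v\in N_H(D)$ because $B$ is connected, and every other vertex of $N_H(D)$ lies in $N_H(B)$. ∎

### 5.2 When $G[U]$ has a hole

**Proposition 9.** *If $G[U]$ is not chordal, one can compute in polynomial time a branching family of weight at most $19/21$ that is successful whenever a solution exists.*

*Proof.* **The shape of a hole.** Let $C$ be any hole of $G[U]$, and let $s\in V(C)\cap S$. Follow $C$ from $s$ in one direction. By (N), the next vertex lies in $Q$ or in a child. In the second case, Lemmas 6 and 8 show that $C$ leaves this child at a vertex of $Q$ that is nonadjacent to $s$.

The two directions thus give paths $P_1,P_2$ from $s$ to vertices $q_1,q_2\in Q$. Each $P_i$ is either a single edge or is *long*, meaning that its ends are nonadjacent and its interior lies in a child $D_i$. Since $Q$ is a clique, either $q_1=q_2$ or $q_1q_2$ is an edge of $C$. Hence $V(C)=V(P_1)\cup V(P_2)$. In particular, $s$ is the only vertex of $C$ in $S$, and at least one $P_i$ is long.

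Now choose $C$ so that $s$ has the largest possible degree. This takes polynomial time, because Lemma 4(a) reduces finding a hole through a given vertex to path searches.

**Each long path gives a channel.** Let $P_i$ be long. We check (1) for $(D_i,q_i,s)$. Suppose that it fails for some $t\in N_S(D_i)\setminus N(q_i)$. Since $N_S(D_i)$ is a clique and the instance is nested, $N[s]\subsetneq N[t]$.

Then $t$ is adjacent to both ends of the induced path $C-s$, but not to its interior vertex $q_i$. By Lemma 4(c), there is a hole within $V(C-s)\cup\{t\}\subseteq U$. It contains $t$, contradicting the choice of $C$.

**Every solution contains $q_1$ or $q_2$, or cuts one of these channels.** Suppose that a solution $X$ does neither. For each long $P_i$, take an induced $s$–$q_i$ path $P_i'$ with interior in $D_i\setminus X$.

Suppose first that only one path is long, say $P_1$. As $V(P_1)\subseteq N[D_1]$, Lemma 6 gives $q_2\notin N[D_1]$. Then $P_1'$ and $q_2$ form a hole of $G-X$.

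Suppose next that both are long. Then $D_1\ne D_2$, since otherwise $V(C)\subseteq N[D_1]$. So the neighbours of $s$ on $P_1'$ and $P_2'$ are distinct and nonadjacent. They are joined by the walk consisting of $P_1'-s$, the edge $q_1q_2$ if $q_1\ne q_2$, and $P_2'-s$. Its interior avoids $N[s]$, so Lemma 4(a) gives a hole of $G-X$. Both cases are contradictions.

**The family.** Take $\{q_1\}$ and $\{q_2\}$. For each of the at most two channels, add $\{y^*\}$ and the members of $\mathcal Z$ from Lemma 7. By the preceding claim and Lemma 7(a), this family is successful whenever a solution exists. Its weight is at most $4/7+2/6=19/21$. ∎

### 5.3 When $G[U]$ is chordal

**Proposition 10.** *If $G[U]$ is chordal, one can compute in polynomial time one of the following.*

**(I)** *A branching family of weight at most $16/21$ that is successful whenever a solution exists.*

**(II)** *A branching family $\mathcal F$ of weight at most $10/21$ and an instance $(G',S',k)$ with $|S'|=|S|-1$ and $G'-S'=H$, such that:*

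* *every solution of $(G',S',k)$ is a solution of $(G,S,k)$;*
* *if $(G,S,k)$ has a solution, then $\mathcal F$ is successful or $(G',S',k)$ has a solution.*

*Proof.* The graph $G[N[B]]$ is chordal and $N_H(B)$ is a clique, but $B$ is not a pocket. So $N_S(B)$ is not a clique. Choose distinct nonadjacent $s_1,s_2\in N_S(B)$ with the largest possible sum of degrees. If $s_i$ is adjacent to $v$, put $D_i=\emptyset$. Otherwise let $D_i$ be a child containing a neighbour of $s_i$.

**Step 1: if $D_i\neq\emptyset$, then $(D_i,v,s_i)$ is a channel.**

Say $i=1$, and suppose that (1) fails for some $t\in N_S(D_1)\setminus N(v)$. As before, $N[s_1]\subsetneq N[t]$. In particular $t$ is adjacent to $s_1$, so $t\ne s_2$. By the choice of the pair, $t$ is adjacent to $s_2$ as well.

Take an induced $s_1$–$s_2$ path with interior in $B$. Children are pockets, so no child contains neighbours of both $s_1$ and $s_2$. The path therefore passes through $v$. By Lemma 4(b), applied in $G[U]$, the vertex $t$ is adjacent to $v$. This is a contradiction.

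**Step 2: solutions that break the connection.**

Call a solution *intact* if it avoids $v$ and cuts none of the at most two channels from Step 1. Let $\mathcal F$ consist of $\{v\}$ and the members of the families $\mathcal Z$ of these channels. Its weight is at most $1/7+2/6=10/21$.

Since $N[v]\subseteq U$, the graph $G[N[v]]$ is chordal. By Lemma 7(b), if some solution is not intact, then $\mathcal F$ is successful. It remains to handle intact solutions.

For every intact solution $X$, the uncut channels give a connected set
$$M_X\subseteq(\{v\}\cup D_1\cup D_2)\setminus X$$
that contains $v$, a neighbour of $s_1$ and a neighbour of $s_2$. The algorithm does not know $M_X$. It uses instead the set
$$A=N[v]\cup N[s_1]\cup N[s_2]\cup D_1\cup D_2.$$
If $D_i\ne\emptyset$, then $N_H(D_i)$ is a clique containing $v$, and $N_S(D_i)$ is a clique containing $s_i$. Therefore
$$N[\{v,s_1,s_2\}\cup D_1\cup D_2]=A.\tag{2}$$

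Let $O=V(G)\setminus U$. There are no edges between $O$ and $B$, and $A\cap O\subseteq N(s_1)\cup N(s_2)$. A *conflict* is an edge $ab$ such that, for some $i\in\{1,2\}$,
$$a\in O\cap N(s_i)\quad\text{and}\quad b\in A\setminus N[s_i].$$

**Step 3: if $ab$ is a conflict, every intact solution contains $a$ or $b$.**

Say $i=1$, and suppose that an intact solution $X$ avoids $a$ and $b$. The set $M_X$ lies in $B$, so it avoids $N[a]$.

If $a$ is adjacent to $s_2$, then $s_1$ and $s_2$ are nonadjacent neighbours of $a$ joined through $M_X$.

Otherwise $b\ne s_2$. Also $b\notin B$, because $b$ is adjacent to $a$. By the definition of $A$, the vertex $b$ is adjacent to $v$ or to $s_2$. So $s_1$ and $b$ are nonadjacent neighbours of $a$ joined through the connected set $M_X\cup\{s_2\}$, which avoids $N[a]$.

In both cases Lemma 4(a) gives a hole of $G-X$, a contradiction.

If there is a conflict $ab$, add $\{a\}$ to $\mathcal F$, and add $\{b\}$ if $b\notin S$. The resulting weight is at most $10/21+2/7=16/21$, and we have outcome (I). From now on, assume that there is no conflict.

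**Step 4: no hole of $G[A]$ contains $s_1$ or $s_2$.**

Suppose that a hole $C$ of $G[A]$ contains, say, $s_1$. Since there is no conflict, a vertex of $C$ in $O\cap N(s_i)$ has both of its neighbours on $C$ in $N[s_i]$. Such a vertex cannot exist if $s_i$ itself lies on $C$.

As $G[U]$ is chordal, $C$ meets $O$. By the preceding observation, every vertex of $V(C)\cap O$ is adjacent to $s_2$, the vertex $s_2$ is not on $C$, and both neighbours on $C$ of every vertex of $V(C)\cap O$ are adjacent to $s_2$.

Walk along $C$ from $s_1$ in each direction, stopping at the first neighbour of $s_2$. Both walks stop before reaching $O$. Together they form an induced path in $G[U]$ that has $s_1$ in its interior and on which only the ends are adjacent to $s_2$. Adding $s_2$ gives a hole of $G[U]$, a contradiction.

**Step 5: merging.**

Obtain $G'$ from $G$ by deleting $s_1$ and $s_2$ and adding a vertex $w$ with neighbourhood $A\setminus\{s_1,s_2\}$. Put $S'=(S\setminus\{s_1,s_2\})\cup\{w\}$. Then $G'-S'=H$ and $|S'|=|S|-1$.

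*Every solution $X$ of $(G',S',k)$ is a solution of $(G,S,k)$.* Suppose that $C$ is a hole of $G-X$. It contains $s_1$ or $s_2$, since otherwise it is a hole of $G'-X$. By Step 4, it has a vertex $z\notin A$.

Walk along $C$ from $z$ in each direction, stopping at the first vertex of $A$. Since $N[s_1]\cup N[s_2]\subseteq A$, neither walk reaches $s_1$ or $s_2$. Together they form an induced path of $G'-X$ with ends in $A$ and nonempty interior outside $A$. Adding $w$ gives a hole of $G'-X$, a contradiction.

*Every intact solution $X$ of $(G,S,k)$ is a solution of $(G',S',k)$.* A hole of $G'-X$ must contain $w$. Removing $w$ leaves an induced path $R$ of $G-X$ with ends in $A$ and nonempty interior outside $A$.

Each end of $R$ has a neighbour outside $A$. By (2), it does not belong to $\{v,s_1,s_2\}\cup D_1\cup D_2$, and so it is adjacent to $v$, $s_1$ or $s_2$. Hence the ends of $R$ are joined by a path $W$ with interior in the connected set $M_X\cup\{s_1,s_2\}$. This set avoids $X$, and its closed neighbourhood lies in $A$ by (2). Lemma 4(c) gives a hole of $G-X$, a contradiction.

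Together with Step 2, these two statements give outcome (II). ∎

## 6. The algorithm

### Proof of Theorem 3

Given an instance $(G,S,k)$, apply the first rule that fits.

1. If $G$ is chordal, return $\emptyset$.
2. If $G$ has a hole of length four, branch on the singletons of its vertices outside $S$. There are at most three.
3. If the instance is not nested, uncross an edge of $G[S]$ whose ends have incomparable closed neighbourhoods, and recurse.
4. Compute $U$ as in Section 5.1. If $G[U]$ is not chordal, branch on the family from Proposition 9.
5. Otherwise apply Proposition 10 and branch on the family it returns. In outcome (II), also recurse on $(G',S',k)$.

Return a solution if some recursive call yields one. Otherwise report that there is none.

Rules 1 and 2 are clearly correct. The other rules are correct by Lemma 5 and Propositions 9 and 10. Each rule takes polynomial time apart from its recursive calls, and the number of vertices never increases.

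Rule 3 preserves $k$ and $|S|$ and is applied at most $n^3$ times in a row. Every other recursive call decreases $k+|S|$. We may assume $k\le n$, so the recursion has polynomial depth and uses polynomial space.

Define
$$\Phi(G,S,k)=7^k(21/11)^{|S|}\ge1.$$
Deleting a set $Z$ multiplies $\Phi$ by $7^{-|Z|}$, and merging multiplies it by $11/21$. The table bounds the sum of $\Phi$ over all recursive calls, divided by its current value.

| Rule | Upper bound on the ratio |
|---|---|
| 2 | $3/7$ |
| 3 | $1$ |
| 4 | $19/21$ |
| 5, outcome (I) | $16/21$ |
| 5, outcome (II) | $10/21+11/21=1$ |

By induction on its height, the recursion tree has at most $\Phi(G,S,k)$ leaves. Its depth is polynomial, so the total time is $7^k(21/11)^{|S|}n^{O(1)}$. ∎

### Proof of Theorem 1

Order the vertices of $G$ arbitrarily, and let $G_j$ be the subgraph induced by the first $j$ of them. For $j=1,\dots,n$ we compute a chordal deletion set of $G_j$ of size at most $k$, starting from the empty set for $G_0$. If some $G_j$ has none, then neither does $G$.

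Given such a set for $G_{j-1}$, add the $j$th vertex to it. This gives a chordal deletion set $W$ of $G_j$ with $|W|\le k+1$. For every $I\subseteq W$ with $|I|\le k$, apply Theorem 3 to
$$(G_j-I,\;W\setminus I,\;k-|I|).$$
Any solution of this instance, together with $I$, is a chordal deletion set of $G_j$ of size at most $k$. Conversely, if $X$ is such a set, then $X\setminus W$ is a solution for $I=X\cap W$.

Up to a polynomial factor, the running time is at most
$$\sum_{i=0}^{k}\binom{k+1}{i}7^{k-i}\left(\frac{21}{11}\right)^{k+1-i}\le\left(1+\frac{147}{11}\right)^{k+1}=\left(\frac{158}{11}\right)^{k+1}.$$
Since $158/11<14.37$, the theorem follows. ∎

### Proof of Corollary 2

We use the monotone local search theorem of Fomin, Gaspers, Lokshtanov and Saurabh [6]. Suppose that an input of size $N$ implicitly defines a family of subsets of an $n$-element set. Suppose also that, given a subset $Y$ and an integer $k$, one can decide in time $c^kN^{O(1)}$ whether adding at most $k$ elements to $Y$ can give a member of the family. Then one can decide deterministically in time $(2-1/c)^{n+o(n)}N^{O(1)}$ whether the family is nonempty.

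Apply this to the chordal deletion sets of $G$ of size at most $\ell$. The extension question is ChVD on $G-Y$ with budget $\min(k,\ell-|Y|)$, the answer being negative if $|Y|>\ell$. So we may take $c=158/11$, which gives $2-1/c=305/158<1.931$.

Trying every $\ell$ gives the optimum value. An optimal deletion set is found by repeatedly deleting a vertex whose removal lowers the optimum by one. This takes polynomially many calls. ∎

## 7. Remaining questions

We do not claim that the dependence on $k$ is optimal. The usual argument against time $2^{o(k)}n^{O(1)}$ assumes the Exponential Time Hypothesis, which recent preprints report to be false; see [16] for consequences for other deletion problems. Nothing in this paper depends on that hypothesis or on its failure.

The algorithm of Cao and Marx also handles edge deletions and additions. Our proof does not cover these, because uncrossing need not commute with editing edges incident with $S$.
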